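\documentclass[a4paper,12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F_2}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mk}{\mathfrak m}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[The exponents of the $p$-approximation property]{On the set of exponents for which a discrete group has the $p$-approximation property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which subsets of $(1,\infty)$ occur as the set of exponents $p$ for which a discrete group has the $p$-approximation property. The known duality and monotonicity in $p$ are the only restrictions, and every admissible set is realized by a two-generated exact group with the Haagerup property. The same groups realize these sets for $p$-weak amenability and for the $p$-operator invariant translation approximation property. In particular, an exact group with the Haagerup property need not have the approximation property of Haagerup and Kraus. We also construct an amalgamated product of two free groups that fails the $p$-approximation property for every $p$.
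\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The approximation property (AP) of Haagerup and Kraus \cite{HK} asks for a method of summing operator-valued Fourier series on a group. An, Lee and Ruan \cite{ALR} introduced a version of it for each $p\in(1,\infty)$, the $p$-AP, together with a bounded version called $p$-weak amenability. They showed that a discrete group $\Gamma$ has the $p$-AP exactly when its reduced $L^p$ operator algebra $F^p_\lambda(\Gamma)$ has the $p$-operator approximation property ($p$-OAP). Chung \cite{Chung} proved that this is also equivalent to the $p$-OAP of the invariant $\ell^p$ uniform Roe algebra $B^p_u(|\Gamma|)^\Gamma$ and, for exact groups, to the $p$-operator invariant translation approximation property ($p$-operator ITAP).

These results concern one exponent at a time, and leave open how many different properties there are. Two relations between exponents are known. The $p$-AP depends only on $p^*=\max\{p,p'\}$, where $p'$ is the conjugate exponent \cite[Proposition~2.3]{Ver}, and the $q$-AP implies the $p$-AP when $2\leq q\leq p$ \cite[Proposition~6.3]{ALR}. Thus
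\[
I(\Gamma)=\{p\in[2,\infty):\Gamma\text{ has the $p$-AP}\}
\]
is empty or has the form $(r,\infty)$ or $[r,\infty)$. Groups with the AP have $I(\Gamma)=[2,\infty)$. Lattices in simple Lie groups of higher rank fail the AP \cite{LdlS,HdL}, and Vergara \cite{Ver} showed that they have $I(\Gamma)=\emptyset$ when the center is finite.

Our main result is that every possibility occurs (Theorem~\ref{thm:main}). For each set $I$ of one of these three forms there is a two-generated exact group $\Gamma$ with the Haagerup property such that, for all $p\in(1,\infty)$,
\[
\Gamma\text{ has the $p$-AP}
\quad\Longleftrightarrow\quad
\Lambda_p(\Gamma)=1
\quad\Longleftrightarrow\quad
p^*\in I.
\]
Here $\Lambda_p$ is the $p$-weak amenability constant. Consequently the $p$-approximation properties for $p\geq2$ are pairwise distinct, and so are the corresponding properties of group algebras and invariant uniform Roe algebras (Corollary~\ref{cor:roe}).

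The construction also gives two results about the classical AP. Osajda \cite{Osajda} found groups with the Haagerup property that fail the AP because they are not exact. We obtain exact examples (Corollary~\ref{cor:haagerup}). Moreover, although the AP is preserved by extensions \cite{HK}, it is not preserved by amalgamated free products, even when both factors are free groups (Theorem~\ref{thm:amalgam}). To our knowledge, the exact groups without the AP in the literature all owe this failure to higher-rank groups or buildings.

The threshold in $p$ comes from a uniqueness problem for holomorphic functions. If $\psi$ is of negative type and $p>2$, then $e^{-z\psi}$ is a contractive multiplier for $z$ in a sector of half-angle $\arcsin(1-2/p)$. When the values of $\psi$ satisfy a Blaschke condition in the dual sector, this produces finitely supported multipliers. In the other direction, we construct groups on which every multiplier obeys prescribed inequalities coming from random walks on cubes (Theorem~\ref{thm:realization}). When the lengths occurring in these inequalities are dense enough, they force a multiplier that vanishes at infinity to stay away from the constant function $1$. The two critical densities coincide.

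Several ingredients have well-known precedents. Disproving an approximation property by a Cauchy sequence of functionals goes back to Enflo \cite{Enflo}, and for groups to Lafforgue and de la Salle \cite{LdlS}. Our matching of consecutive levels resembles the partitions of Szankowski \cite{Sz}. Prescribing finite graphs inside a group is the idea of Gromov's graphical small cancellation, and we obtain walls from $\Z/2$-covers as in \cite{AGS,Osajda}. Our square complexes are $\mathcal{VH}$-complexes in the sense of Wise \cite{Wise}. Analytic families of multipliers were used to prove weak amenability in \cite{dCH,GH}. The angle above is the one in \cite{LP}, and the vectors in Lemma~\ref{lem:sector} are complex versions of those used for nonsingular Gaussian actions \cite{AIM}.

Section~2 fixes notation. Section~3 proves the criterion for $p$-weak amenability, and Section~4 proves the approximation result behind the failure of the $p$-AP. Section~5 constructs the groups, and Section~6 constructs their functions of negative type. Section~7 contains the main theorems.

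\section{Preliminaries}

All groups are countable and discrete. Pairings are bilinear, and $\|T\|_p$ is the operator norm of a matrix $T$ between $\ell^p$ spaces. We write $\lambda_p(\nu)$ for convolution by $\nu$ on $\ell^p$ of a group, and $\F$ for the field with two elements.

\subsection{Multipliers and the $p$-approximation property}

We abbreviate the space $M_{cb}A_p(\Gamma)$ of $p$-completely bounded multipliers to $M_p(\Gamma)$. By \cite[Proposition~8.4 and Theorem~8.6]{Daws}, the norm $\|u\|_{M_p}$ is the infimum of $\sup_x\|\eta_x\|_{p'}\sup_y\|\xi_y\|_p$ over all factorizations
\begin{equation}\label{eq:factor}
u(x^{-1}y)=\langle\eta_x,\xi_y\rangle,
\qquad \eta_x\in L^{p'}(\mu),\quad \xi_y\in L^p(\mu).
\end{equation}
This norm is submultiplicative. It is not increased by composition with a homomorphism or by extension by zero from a subgroup. Inversion in $\Gamma$ induces an isometry of $M_p(\Gamma)$ onto $M_{p'}(\Gamma)$, so it suffices to consider $p\geq2$.

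The space $M_p(\Gamma)$ is the dual of the completion $Q_p(\Gamma)$ of the finitely supported functions in the norm
\[
\|\omega\|_{Q_p}=\sup\{|\langle u,\omega\rangle|:\|u\|_{M_p}\leq1\},
\qquad \langle u,\omega\rangle=\sum_g u(g)\omega(g);
\]
see \cite{ALR}. In particular, the triangle inequality in $M_p(\Gamma)$ applies to integrals of multipliers defined pointwise.

The group $\Gamma$ has the \emph{$p$-AP} if $1$ is in the weak$^*$ closure of the finitely supported functions. The constant $\Lambda_p(\Gamma)$ is the infimum of all $C$ such that $1$ is a pointwise limit of finitely supported functions of $M_p$-norm at most $C$. The group is \emph{$p$-weakly amenable} if $\Lambda_p(\Gamma)<\infty$, and it then has the $p$-AP. The $p$-AP passes to subgroups by restriction, and to extensions by \cite[Theorem~7.6]{Chung}.

\begin{lem}\label{lem:criterion}
Let $\omega_j$ be finitely supported functions on $\Gamma$ with pairwise disjoint supports. If $\sum_j\|\omega_j-\omega_{j-1}\|_{Q_p}<\infty$ and $\langle1,\omega_j\rangle\to1$, then $\Gamma$ does not have the $p$-AP.
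\end{lem}

\begin{proof}
The limit of $(\omega_j)$ in $Q_p(\Gamma)$ annihilates all finitely supported functions and takes the value $1$ on the function $1$.
\end{proof}

\begin{lem}\label{lem:holder}
Let $V,V'$ be finite sets of the same cardinality. Let $\eta_a$ $(a\in V)$ and $\xi_b$ $(b\in V')$ lie in the unit balls of $L^{p'}(\mu)$ and $L^p(\mu)$. Then every $V\times V'$ matrix $T$ satisfies
\[
\Big|\frac1{|V|}\sum_{a,b}T_{ab}\langle\eta_a,\xi_b\rangle\Big|\leq\|T\|_p.
\]
\end{lem}

\begin{proof}
At each point of the measure space,
\[
\Big|\sum_{a,b}T_{ab}\eta_a\xi_b\Big|
\leq\|T\|_p\Big(\sum_a|\eta_a|^{p'}\Big)^{1/p'}\Big(\sum_b|\xi_b|^p\Big)^{1/p}.
\]
Integrate and apply H\"older's inequality.
\end{proof}

\subsection{The critical sector}

Let $S(\theta)$ be the closed sector $|\arg z|\leq\theta$, including $0$. For $2<p<\infty$, put
\[
\theta_p=\arcsin\Big(1-\frac2p\Big),\qquad \sigma_p=\frac{\pi}{2\theta_p}-1.
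\]
Then $\sigma_p$ is positive and strictly decreasing in $p$. For $w=s+it$ with $s,t$ real, put $w^\sharp=(p-1)s-it$. We have $ww^\sharp=(p-1)s^2+t^2+i(p-2)st$ and $\tan\theta_p=(p-2)/(2\sqrt{p-1})$. Hence
\begin{equation}\label{eq:sector}
\{ww^\sharp:w\in\mathbb C\}=S(\theta_p).
\end{equation}

\subsection{Square complexes and permanence properties}

A square complex is nonpositively curved if its vertex links have girth at least $4$. A complex of groups over a connected square complex, whose local developments satisfy this condition, is developable, and its simply connected development is CAT(0) \cite[Theorem~III.$\mathcal C$.4.17]{BH}. Local finiteness is not required.

We use the following standard facts about a CAT(0) square complex; see \cite{BH,Chepoi}. Local geodesics are geodesics, and geodesics between given points are unique. The edge-path metric, denoted by $\dist$, is of negative type. The vertices on shortest edge paths from $x$ to $y$ span a finite convex subcomplex $[x,y]$. A vertex $c\neq x$ has one or two neighbors closer to $x$. If there are two, they lie with $c$ in a square whose fourth corner is two steps closer to $x$ than $c$ is.

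Exactness passes to subgroups, extensions and increasing unions, and a group acting on a tree with exact vertex stabilizers is exact \cite[Chapter~5]{BO}, \cite{Tu}. A group has the \emph{Haagerup property} if it has a proper function of negative type. This property passes to subgroups, to direct sums, and to extensions with amenable quotient \cite[Section~6.1]{CCJJV}.

\section{Functions of negative type and $p$-weak amenability}

In this section $2<p<\infty$. We show that a proper function of negative type gives $p$-weak amenability if it does not take too many different values.

\begin{lem}\label{lem:sector}
If $\psi$ is a function of negative type on $\Gamma$, then $\|e^{-z\psi}\|_{M_p}\leq1$ for all $z\in S(\theta_p)$.
\end{lem}

\begin{proof}
Choose centered, jointly Gaussian real random variables $Z_x$ with $\mathbb E(Z_x-Z_y)^2=\psi(x^{-1}y)$, and put $v_x=\mathbb EZ_x^2$. By \eqref{eq:sector}, write $2z=ww^\sharp$. Let $s=\re w$, so that $w+w^\sharp=ps$, and define
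\[
\xi_y=\exp\big(wZ_y-\tfrac12psw\,v_y\big),\qquad
\eta_x=\exp\big(w^\sharp Z_x-\tfrac12psw^\sharp v_x\big).
\]
Then $|\xi_x|^p=|\eta_x|^{p'}=\exp(psZ_x-\frac12p^2s^2v_x)$ has expectation $1$, and
\[
\mathbb E(\eta_x\xi_y)
=\exp\big(-\tfrac12ww^\sharp(v_x+v_y-2\mathbb EZ_xZ_y)\big)
=e^{-z\psi(x^{-1}y)}.\qedhere
\]
\end{proof}

\begin{thm}\label{thm:blaschke}
Let $\psi$ be a proper function of negative type on $\Gamma$, and let $\Sigma$ be its set of nonzero values, taken without multiplicity. If
\[
\sum_{s\in\Sigma}s^{-1-1/\sigma_p}<\infty,
\]
then $\Lambda_p(\Gamma)=1$.
\end{thm}

\begin{proof}
Put $\theta=\theta_p$, $\alpha=\pi/2-\theta$ and $\gamma=\pi/(2\alpha)=1+1/\sigma_p$. Let $\mathcal C$ be the positively oriented boundary of $-1+S(\alpha)$. If $w=-1+\rho e^{\pm i\alpha}\in\mathcal C$ and $\zeta=e^{\pm i\theta}$, then $\re(\zeta w)=-\cos\theta$ and
\[
(\psi-w)^{-1}=\zeta\int_0^\infty e^{y\zeta w}e^{-y\zeta\psi}\,dy.
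\]
By Lemma~\ref{lem:sector}, $\|(\psi-w)^{-1}\|_{M_p}\leq1/\cos\theta$ on $\mathcal C$.

The function $\phi(w)=(w+2)^\gamma$ maps the interior of $-2+S(\alpha)$ onto the right half-plane, and $\sum_{s\in\Sigma}1/\phi(s)<\infty$. Hence the Blaschke products
\[
b_N(w)=\prod_{s\in\Sigma,\ s>N}\frac{\phi(s)-\phi(w)}{\phi(s)+\phi(w)}
\]
are holomorphic and bounded by $1$ on that open sector, and tend to $1$ pointwise as $N\to\infty$. For $\varepsilon>0$, the function $e^{-\varepsilon w}$ decays exponentially there, since $\alpha<\pi/2$. Cauchy's formula gives
\[
(b_N(\psi)-1)e^{-\varepsilon\psi}
=\frac1{2\pi i}\int_{\mathcal C}(b_N(w)-1)e^{-\varepsilon w}(w-\psi)^{-1}\,dw.
\]
By dominated convergence, $b_N(\psi)e^{-\varepsilon\psi}\to e^{-\varepsilon\psi}$ in $M_p(\Gamma)$. The function $b_N(\psi)$ is supported in the finite set $\{\psi\leq N\}$. Finally, $e^{-\varepsilon\psi}$ has norm $1$ and tends to $1$ pointwise as $\varepsilon\to0$.
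\end{proof}

\section{Polynomials in the random walk on a cube}

Let $P_N$ be the Markov operator of the simple random walk on $\F^N$, that is, the average of the translations by the $N$ basis vectors. In this section we construct the coefficients of the functions $\omega_j$ to which Lemma~\ref{lem:criterion} will be applied. For a set $K\subseteq\mathbb C$, let $K_\delta$ be its closed $\delta$-neighborhood.

\begin{lem}\label{lem:range} (cf.\ \cite{LP})
For $2<p<\infty$ there is a compact convex subset $K$ of the closed unit disc with the following properties.
\begin{enumerate}
\item[(i)] $K$ contains $1$, is closed under multiplication, and meets the unit circle only in $\{1,-1\}$. Moreover, $1-K\subseteq S(\theta_p)$.
\item[(ii)] For every polynomial $D$, every $N$ and every $0<\delta\leq1$,
\[
\|D(P_N)\|_p\leq\frac2\delta\sup_{K_\delta}|D|.
\]
\end{enumerate}
\end{lem}

\begin{proof}
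Write $f^*=|f|^{p-2}\bar f$. Let $K$ be the convex hull of the compact set of numbers $\langle Rf,f^*\rangle$, where $R$ is the flip on $\ell^p_2$ and $\|f\|_p=1$. Decomposing into orbits shows that $K$ also contains these numbers when $R$ is any fixed-point-free involution of a finite set. Taking tensor products then shows that $K$ is closed under multiplication. Constant vectors give $1\in K$. A point of $K$ of modulus $1$ is extreme, so it has the form $x=\langle Rf,f^*\rangle$. Equality in H\"older's inequality gives $Rf=xf$, and so $x=\pm1$.

For a unit vector $f=(a,b)$ we have $1-\langle Rf,f^*\rangle=(a-b)(a^*-b^*)$. Let $c(t)=b+t(a-b)$. Where $c(t)\neq0$, write $a-b=c(t)w$. Then
\[
(a-b)\frac{d}{dt}c(t)^*=|c(t)|^pww^\sharp\in S(\theta_p).
\]
Integrating over $[0,1]$ completes the proof of (i).

For every unit vector $f$ we have $\langle P_Nf,f^*\rangle\in K$. Hence $\|(x-P_N)f\|_p\geq\delta$ for $x\in\partial K_\delta$. This convex curve has length at most $4\pi$, so (ii) follows from Cauchy's formula.
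\end{proof}

\begin{prop}\label{prop:polynomials}
Let $2\leq p<\infty$, and let $(\tau_j)_{j\geq1}$ be a nondecreasing sequence of positive integers. If $p>2$, assume that
\begin{equation}\label{eq:slow}
\tau_j=O\big(3^{\sigma_pj}j^{-3-3\sigma_p}\big).
\end{equation}
Then there are polynomials $q_j$ with $q_j(1)\to1$ such that the polynomials
\[
D_j(x)=x^{3^j(\tau_{j+1}-\tau_j)}q_j(x)-q_{j-1}(x^3)
\]
satisfy $\sum_{j\geq2}\sup_N\|D_j(P_N)\|_p<\infty$.
\end{prop}

\begin{proof}
Suppose first that $p=2$. Put $g_j(x)=x^{-3^j\tau_{j+1}}\max\{0,1+3^j\log x\}$ for $0<x\leq1$, and $g_j=0$ on $[-1,0]$. These functions are continuous, $g_j(1)=1$, and $x^{3^j(\tau_{j+1}-\tau_j)}g_j(x)=g_{j-1}(x^3)$. Choose $q_j$ within $2^{-j}$ of $g_j$ on $[-1,1]$ and use the spectral theorem.

Now let $p>2$. Write $\theta=\theta_p$, $\sigma=\sigma_p$ and $\beta=1+\sigma$, so that $\beta\theta=\pi/2$. It suffices to define $q_j$ for large $j$. Let $K$ be as in Lemma~\ref{lem:range} and put $\delta_j=3^{-(2+\sigma)j}$. Using principal branches, define
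\[
h(w)=\int_0^\beta w^s\,ds\quad(\re w>0),\qquad
\Phi_j(x)=\exp\big(\beta-h(1-3^j\log x)\big).
\]
The function $\Phi_j$ is holomorphic near $K_{2\delta_j}\cap\{|1-x|\leq1/4\}$. It satisfies $\Phi_j(1)=1$ and $\Phi_{j-1}(x^3)=\Phi_j(x)$ there.

We claim that, for each fixed $A\geq1$ and all large $j$,
\begin{equation}\label{eq:annulus}
|x^{-3^j\tau}\Phi_j(x)|\leq e^{-2^j}
\end{equation}
whenever $0\leq\tau\leq\tau_{j+1}$, $x\in K_{2\delta_j}$ and $A^{-1}j^{-2}\leq|1-x|\leq Aj^{-2}$. Indeed, the number $w=1-3^j\log x$ equals $3^j(1-x)(1+O(j^{-2}))$. Therefore $|w|\asymp3^jj^{-2}$ and $|\arg w|\leq\theta+O(j^{-2})$. For $0\leq s\leq\beta$, concavity of the cosine on $[0,\pi/2]$ gives $\cos(s\arg w)\geq1-s/\beta-O(j^{-2})$. Since $\log|w|\asymp j$, there are $c,c'>0$ such that
\begin{align*}
\re h(w)&\geq|w|^\beta\int_0^\beta|w|^{-y}\Big(\frac y\beta-O(j^{-2})\Big)dy\\
&\geq c|w|^\beta j^{-2}\geq c'|w|\,3^{\sigma j}j^{-2-2\sigma}.
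\end{align*}
By \eqref{eq:slow}, this exceeds $(\tau_{j+1}+1)|w|$ for large $j$. As $|x^{-3^j\tau}|\leq e^{\tau|w|}$, the left side of \eqref{eq:annulus} is at most $e^{\beta-|w|}$. This proves the claim.

Choose smooth functions $0\leq\chi_j\leq1$ on $\mathbb C$, equal to $1$ for $|1-x|\leq j^{-2}$ and to $0$ for $|1-x|\geq2j^{-2}$, with gradient $O(j^2)$. On the interior $U_j$ of $K_{2\delta_j}$, put
\[
g_j(x)=\chi_j(x)x^{-3^j\tau_{j+1}}\Phi_j(x),
\]
with value $0$ where $\chi_j$ vanishes. By \eqref{eq:annulus}, $|\bar\partial g_j|=O(j^2e^{-2^j})$ on $U_j$. The function
\[
g_j(x)-\frac1\pi\int_{U_j}\frac{\bar\partial g_j(z)}{x-z}\,d\mathrm{area}(z)
\]
is holomorphic on $U_j$ and differs from $g_j$ by $O(j^2e^{-2^j})$. By Runge's theorem there is a polynomial $q_j$ with $|q_j-g_j|=O(j^2e^{-2^j})$ on the convex set $K_{\delta_j}$. In particular, $q_j(1)\to1$.

Let $x\in K_{\delta_j}$, with $j$ large. Then $|x|^{3^j\tau_{j+1}}\leq2$. Also $x^3\in K_{9\delta_j}\subseteq K_{\delta_{j-1}}$, since $K$ is closed under multiplication. Thus $D_j(x)$ differs by $O(j^2e^{-2^{j-1}})$ from
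\[
E_j(x)=x^{3^j(\tau_{j+1}-\tau_j)}g_j(x)-g_{j-1}(x^3).
\]
Since $1+x+x^2$ has no zero in $K$, we have $|1-x^3|\asymp|1-x|$ on $K_{\delta_j}$. Hence there is a constant $A$ such that $\chi_j(x)$ and $\chi_{j-1}(x^3)$ both vanish for $|1-x|\geq Aj^{-2}$, and both equal $1$ for $|1-x|\leq A^{-1}j^{-2}$. In the first case $E_j(x)=0$. Otherwise
\[
E_j(x)=\big(\chi_j(x)-\chi_{j-1}(x^3)\big)x^{-3^j\tau_j}\Phi_j(x),
\]
so $|E_j(x)|\leq e^{-2^j}$ by \eqref{eq:annulus}. Lemma~\ref{lem:range}(ii) now gives
$\sup_N\|D_j(P_N)\|_p=O(\delta_j^{-1}j^2e^{-2^{j-1}})$, which is summable.
\end{proof}

\section{Exact groups with prescribed multiplier inequalities}

In this section we show that any sequence of convolution inequalities on finite elementary abelian $2$-groups, subject to a parity condition, can be linked together inside one exact group.

\begin{defn}
A \emph{system} consists of the following data for each $j\geq1$: a finite vector space $B_j$ over $\F$, a nonzero linear functional $\pi_j$ on $B_j$, a nonempty finite set $T_j$ of \emph{types}, and, for each $t\in T_j$, probability measures $\mu_t^+$ on $\pi_j^{-1}(1)$ and $\mu_t^-$ on $\pi_{j+1}^{-1}(1)$. The sets $T_j$ are pairwise disjoint, and $T_0=\emptyset$.
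\end{defn}

\begin{thm}\label{thm:realization}
Given a system and numbers $\varepsilon_j>0$, there are an exact group $G$ and finitely supported functions $m_t$ on $G$, indexed by the types and with pairwise disjoint supports, such that the following hold.
\begin{enumerate}
\item[(i)] $|\langle1,m_t\rangle-1|\leq\varepsilon_j$ for $t\in T_j$.
\item[(ii)] If $2\leq p\leq j$, then for all scalars $(c_t)_{t\in T_{j-1}\cup T_j}$,
\[
\Big\|\sum_tc_tm_t\Big\|_{Q_p}
\leq\Big\|\lambda_p\Big(\sum_{t\in T_{j-1}}c_t\mu_t^-+\sum_{t\in T_j}c_t\mu_t^+\Big)\Big\|_p
+\varepsilon_j\sum_t|c_t|.
\]
\end{enumerate}
\end{thm}

The construction depends on integers $2\leq k_1<k_2<\cdots$, and the only requirement will be that each $k_j$ is large enough. We call the integers $k\geq k_1$ \emph{levels}, and say that $k$ lies in \emph{block} $j$ if $k_j\leq k<k_{j+1}$. In estimates at such a level, implied constants depend on $j$ and on the system, but not on $k$ or on the sequence $(k_i)$.

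\subsection{Marked matrices and letters}

Let $k$ lie in block $j$. Its \emph{upper types} are the elements of $T_j$. If $k=k_j$, its \emph{lower types} are the elements of $T_{j-1}$, and we put $\mu_{k,t}=\mu_t^-$. If $k>k_j$, its lower types are the elements of $T_j$, and we put $\mu_{k,t}=\mu_t^+$.

A \emph{mark} at level $k$ is a triple $(+,t,b)$ with $t$ an upper type, or $(-,t,b)$ with $t$ a lower type, where $b\in\pi_j^{-1}(1)$ is called the \emph{symbol}. Put
\[
\rho(+,t,b)=\frac{\mu_t^+(b)}{k^2},\qquad
\rho(-,t,b)=\frac{\mu_{k,t}(b)}{4(k-1)^2},\qquad
L_k=\frac{4^k}{k^2}.
\]
The \emph{positions} at level $k$ are the pairs $(x,y)\in\F^k\times\F^k$.

\begin{lem}\label{lem:marks}
If $k_j$ is large enough, then at each level $k$ in block $j$ one can assign at most one mark to each position so that the following hold, where $n=2^k$.
\begin{enumerate}
\item[(i)] For every mark $\mk$ and every $\epsilon:\F^k\to\{1,-1\}$,
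\[
\big\|\big[(1_\mk(x,y)-\rho(\mk))\,\epsilon(x+y)\big]_{x,y}\big\|_2\leq4\sqrt n,
\]
where $1_\mk$ is the indicator of the positions marked $\mk$.
\item[(ii)] Every row and every column has $O(k^{-2}n)$ marked positions.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\sum_\mk\rho(\mk)=O(k^{-2})$, which is at most $1$ for large $k$. Mark the positions independently, choosing $\mk$ with probability $\rho(\mk)$. Fix $\mk$, $\epsilon$ and two real unit vectors. By Hoeffding's inequality, the corresponding coefficient of the matrix in (i) exceeds $2\sqrt n$ in modulus with probability at most $2e^{-8n}$. The unit sphere of $\mathbb R^n$ has a $1/4$-net with at most $9^n$ points, and the norm of a real matrix is at most twice its largest coefficient on this net. There are $2^n$ choices of $\epsilon$. So (i) fails with probability $O(162^ne^{-8n})$. By Hoeffding's inequality again, the probability that some row or column count exceeds its mean by $k^{-2}n$ is at most $2n\exp(-2k^{-4}n)$. Both bounds tend to $0$.
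\end{proof}

Fix such markings. Consider pairs $w=((x,y),(x',y'))$ consisting of a position at level $k$ with an upper mark and a position at level $k+1$ with a lower mark of the same type. Let $W_k$ be a maximal family of these pairs such that
\begin{equation}\label{eq:matching}
\text{each of }(x,y),\ (x',y'),\ (x,x'),\ (y,y')\text{ determines }w\in W_k.
\end{equation}
We call its members \emph{letters}, and write $W_{k,t}$ for those of type $t$. A marked position is \emph{used} if it belongs to a letter.

\begin{lem}\label{lem:letters}
We have $|W_{k,t}|=L_k(1+O(k^{-2}))$. The number of unused marked positions at level $k$ is $O(k^{-2}L_k)$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:marks}(i) to $\epsilon=1$ and constant vectors. It shows that the upper positions of type $t$ at level $k$, and the lower positions of type $t$ at level $k+1$, both number $L_k+O(2^{3k/2})$. Suppose that one of the former, $(x,y)$, is unused. By maximality, each unused position of the latter kind lies in a row already paired with $x$ or in a column already paired with $y$. By Lemma~\ref{lem:marks}(ii), there are $O(k^{-4}4^k)$ such positions. Thus in all cases one of the two sets has $O(k^{-2}L_k)$ unused positions, and hence so does the other. Both assertions follow.
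\end{proof}

\subsection{The group}

Define a square complex $Y$ as follows. It has two \emph{base vertices} $o_0,o_1$, and a \emph{cone vertex} $c_k$ for each level. For $i\in\{0,1\}$ and $x\in\F^k$ there is an edge $e^i_{k,x}$ joining $o_i$ to $c_k$. Each letter $((x,y),(x',y'))\in W_k$ gives a square with corners $o_0,c_k,o_1,c_{k+1}$ and sides
\[
e^0_{k,x},\quad e^1_{k,y},\quad e^1_{k+1,y'},\quad e^0_{k+1,x'}.
\]
The link of $c_k$ is the bipartite graph on $\F\times\F^k$ whose edges are the used positions at level $k$. The links of $o_0$ and $o_1$ are bipartite by the parity of the level. By \eqref{eq:matching}, no link has multiple edges. Hence $Y$ is nonpositively curved.

Let $k$ lie in block $j$. Let $V_k$ be the vector space of families $a=(a_r)_{r\in\F^k}$ with $a_r\in B_j$. Write $b^{(r)}$ for the family equal to $b$ at $r$ and to $0$ elsewhere. The linear map
\[
V_k\longrightarrow\F\times\F^k,\qquad
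a\longmapsto(i(a),x(a))=\sum_r\pi_j(a_r)\,(1,r)
\]
is onto. Let $A_k$ be its kernel, and let $V_k^0$ and $V_k^1$ be the sets where $i(a)=0$ and $i(a)=1$. Define a graph $\Theta_k$ on $V_k$ by joining $a\in V_k^0$ to $a+b^{(r)}\in V_k^1$ whenever $(x(a),x(a)+r)$ is a used position with symbol $b$. We call $r$ the \emph{color} of this edge.

The graph $\Theta_k$ is bipartite without multiple edges. The color of an edge and either endpoint determine its position, and hence its symbol. Therefore
\begin{equation}\label{eq:color}
\text{distinct edges of $\Theta_k$ of the same color are disjoint.}
\end{equation}
The group $A_k$ acts freely on $\Theta_k$ by translation, and the quotient is the link of $c_k$ in $Y$.

We thus obtain a complex of groups over $Y$, with local group $A_k$ at $c_k$ and all other local groups trivial, whose local development at $c_k$ has link $\Theta_k$. Its twisting elements are the transition elements of the covering $\Theta_k\to\Theta_k/A_k$; there is no cocycle condition in dimension two. It is nonpositively curved. Let $G$ be its fundamental group, and $X$ its simply connected development.

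Then $G$ acts on the CAT(0) square complex $X$ with quotient $Y$, and acts freely on the vertices over $o_0$ and $o_1$. A vertex over $c_k$ has stabilizer $A_k$ and link $\Theta_k$, up to isomorphism. We use the terms base vertex, cone vertex and level in $X$ as well.

\begin{lem}\label{lem:exact}
The group $G$ is exact.
\end{lem}

\begin{proof}
Call an edge over $e^i_{k,x}$ even or odd according to the parity of $i+k$. The parities alternate around each square. Hence the hyperplanes dual to odd edges are pairwise disjoint, and $G$ acts on their dual tree. The vertices of this tree are the components of the graph formed by all vertices and all even edges of $X$. These components are locally convex in $X$, so they are trees. The stabilizer of a component acts on it with finite vertex stabilizers and is therefore exact. It follows that $G$ is exact.
\end{proof}

Fix lifts $\tilde o_0,\tilde o_1\in X$. The square of a letter $w$ has a unique lift containing $\tilde o_0$. Its opposite corner is $g_w\tilde o_1$ for a unique $g_w\in G$. Diagonals of squares are geodesics, so distinct letters give distinct elements $g_w$. Put
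\[
m_{k,t}=\frac1{L_k}\sum_{w\in W_{k,t}}\delta_{g_w}.
\]

\subsection{The multiplier inequalities}

\begin{lem}\label{lem:level}
Let $k$ lie in block $j$, let $2\leq p\leq j$, and let $\|u\|_{M_p(G)}<1$. There is a linear functional $\Xi_k$ on the functions on $\pi_j^{-1}(1)$ such that $|\Xi_k(\nu)|\leq\|\lambda_p(\nu)\|_p$ and
\begin{align*}
\langle u,m_{k,t}\rangle&=\Xi_k(\mu_t^+)+O(k^{-2})&&\text{for upper types }t,\\
\langle u,m_{k-1,t}\rangle&=\Xi_k(\mu_{k,t})+O(k^{-2})&&\text{for lower types }t.
\end{align*}
\end{lem}

\begin{proof}
Put $n=2^k$ and fix a vertex of $X$ over $c_k$. Its neighbor corresponding to $a\in V_k$ is $\iota(a)\tilde o_{i(a)}$ for a unique $\iota(a)\in G$. If an edge $(a,a')\in V_k^0\times V_k^1$ of $\Theta_k$ lies over the letter $w$, then $\iota(a)^{-1}\iota(a')=g_w$. For a $V_k^0\times V_k^1$ matrix $T$, put
\[
\Xi(T)=\frac1{|V_k^0|}\sum_{a,a'}T_{aa'}\,u(\iota(a)^{-1}\iota(a')).
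\]
By \eqref{eq:factor} and Lemma~\ref{lem:holder}, $|\Xi(T)|\leq\|T\|_p$. Define
\[
(R(\nu)f)(a)=\frac1n\sum_{r}\sum_b\nu(b)f(a+b^{(r)}).
\]
This is a corner of an average of direct sums of copies of $\lambda_p(\nu)$. So $\Xi_k(\nu)=\Xi(R(\nu))$ satisfies the required bound.

For a mark $\mk$ with symbol $b$, define
\[
(R_\mk f)(a)=\sum_r1_\mk(x(a),x(a)+r)f(a+b^{(r)}),
\qquad E_\mk=R_\mk-n\rho(\mk)R(\delta_b).
\]
The matrix $E_\mk$ commutes with translations by $A_k$. Every character of $A_k$ extends to a character $\chi:V_k\to\{1,-1\}$, and its isotypic subspace on either side consists of the functions $a\mapsto\chi(a)\xi(x(a))$. On these subspaces $E_\mk$ acts as the matrix of Lemma~\ref{lem:marks}(i), with $\epsilon(r)=\chi(b^{(r)})$. Thus $\|E_\mk\|_2\leq4\sqrt n$. Since $\|E_\mk\|_\infty\leq n$, interpolation gives $\|E_\mk\|_p\leq4n^{1-1/p}$.

Each marked position accounts for $|V_k^0|/n$ entries of $R_\mk$, and $|u|\leq1$. For an upper type $t$, Lemma~\ref{lem:letters} therefore gives
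\begin{align*}
\langle u,m_{k,t}\rangle
&=\frac n{L_k}\sum_b\Xi(R_{(+,t,b)})+O(k^{-2})\\
&=\sum_b\frac{n^2\rho(+,t,b)}{L_k}\,\Xi_k(\delta_b)+O(k^2n^{-1/j})+O(k^{-2}).
\end{align*}
Here $n^2\rho(+,t,b)/L_k=\mu_t^+(b)$ and $k^2n^{-1/j}=O(k^{-2})$. The argument for lower types is the same, since $n^2\rho(-,t,b)/L_{k-1}=\mu_{k,t}(b)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:realization}]
For $t\in T_j$, put $m_t=m_{k_{j+1}-1,t}$. These functions have disjoint supports, and $\langle1,m_t\rangle=1+O(k_j^{-2})$. Let $2\leq p\leq j$ and $\|u\|_{M_p}<1$. For $k_j<k<k_{j+1}$ we have $\mu_{k,t}=\mu_t^+$, so Lemma~\ref{lem:level} gives $\langle u,m_{k,t}-m_{k-1,t}\rangle=O(k^{-2})$. Summing over these $k$ and applying the lemma at level $k_j$, we obtain
\begin{align*}
\langle u,m_t\rangle&=\Xi_{k_j}(\mu_t^+)+O(1/k_j)&&(t\in T_j),\\
\langle u,m_t\rangle&=\Xi_{k_j}(\mu_t^-)+O(1/k_j)&&(t\in T_{j-1}).
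\end{align*}
If $k_j$ is large enough, all these errors are at most $\varepsilon_j$. This gives (i) and (ii), and $G$ is exact by Lemma~\ref{lem:exact}.
\end{proof}

\section{Walls and the Haagerup property}

We now specialize to systems built from cubes. We show that the resulting groups have proper functions of negative type whose values can be controlled.

\subsection{Cubical systems}

Let $(\tau_j)_{j\geq1}$ be a nondecreasing unbounded sequence of positive integers, and put $\tau_0=1$. Choose integers $d_j\geq0$ and let $T_j=\{(j,n):0\leq n\leq d_j\}$. Put $d_0=0$ and
\[
n_j=\max\{3^j(\tau_{j+1}-\tau_j)+d_j,\ 3d_{j-1}\}.
\]
Choose integers $N_j>n_j$, and let $\Omega_j=\F^{N_j}$.

Let $B_j$ be the space of vectors of even Hamming weight in the $\F$-vector space with basis $\{e_v,e'_v:v\in\Omega_j\}$. Let $\pi_j$ be the sum of the unprimed coordinates. For $0\leq n\leq n_j$, let $\nu_{j,n}$ be the law of $e_v+e'_{v'}$, where $(v,v')$ is uniformly distributed among the pairs at Hamming distance $n$ in $\Omega_j$. Put
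\[
\mu^+_{(j,n)}=\nu_{j,\,3^j(\tau_{j+1}-\tau_j)+n},\qquad
\mu^-_{(j,n)}=\nu_{j+1,\,3n}.
\]
We call this a \emph{cubical system} for $(\tau_j)$. In applying Lemma~\ref{lem:marks}, we assign no mark with $\rho(\mk)=0$, as its proof allows.

\begin{lem}\label{lem:cube}
For every polynomial $D(x)=\sum_{n\leq n_j}c_nx^n$,
\[
\Big\|\lambda_p\Big(\sum_nc_n\nu_{j,n}\Big)\Big\|_p
\leq\|D(P_{N_j})\|_p+\frac{n_j^2}{N_j}\sum_n|c_n|.
\]
\end{lem}

\begin{proof}
Let $S_n$ be the operator on $\ell^p(\Omega_j)$ that averages over Hamming spheres of radius $n$, and put $T=\sum c_nS_n$. The convolution norm may be computed on the whole vector space with basis $\{e_v,e'_v\}$. There the operator is
\[
\frac1{|\Omega_j|}\sum_{v,v'}T_{vv'}\lambda_p(\delta_{e_v})\lambda_p(\delta_{e'_{v'}}).
\]
Applying Lemma~\ref{lem:holder} to the translates of two unit vectors bounds its norm by $\|T\|_p$. A walk of $n$ steps repeats a coordinate with probability at most $n^2/(2N_j)$. Conditioned on no repetition, its transition matrix is $S_n$. Hence $\|S_n-P_{N_j}^n\|_p\leq n^2/N_j$.
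\end{proof}

\subsection{A function of negative type}

\begin{prop}\label{prop:walls}
Let $G$ be the group constructed in Section~5 from a cubical system for $(\tau_j)$, with $k_{j+1}-k_j\geq\tau_j$ for all $j$. Then $G$ has a proper function of negative type whose nonzero values belong to
\begin{equation}\label{eq:values}
\bigcup_{j\geq1}\Big\{s\in\frac1{2\cdot3^j}\Z:\ s\geq\frac{\tau_{j-1}}2\Big\}.
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: cuts.}
Let $H:B_j\to\Omega_j$ be the restriction of the linear map sending $e_v$ and $e'_v$ to $v$. Give weight $\tau_j/2$ to each coordinate functional on $B_j$, and weight $3^{-j}$ to each coordinate of $H$. Fix an ordering of this list of functionals. Those that are nonzero on a vector in the support of $\nu_{j,n}$ have total weight $\tau_j+3^{-j}n$. In particular, this total equals
\begin{equation}\label{eq:length}
\tau_{j+1}+3^{-j}n
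\end{equation}
on the supports of both $\mu^+_{(j,n)}$ and $\mu^-_{(j,n)}$.

For $k$ in block $j$, a \emph{cut} of $\Theta_k$ is a pair $(r,\phi)$, where $r\in\F^k$ and $\phi$ is in the list. It has the weight of $\phi$, and we regard it as the function $a\mapsto\phi(a_r)$ on $V_k$. We order cuts lexicographically. A cut can separate the endpoints of an edge only if the edge has color $r$. By \eqref{eq:color}, the edges crossed by one cut are pairwise disjoint.

Using translations by $G$, identify the link of each cone vertex of level $k$ with $\Theta_k$. This identification is unique up to $A_k$, which changes each cut only by a constant. So the relation that a cut at $c$ separates two neighbors of $c$ is well defined and $G$-invariant.

\emph{Step 2: walls.}
Let $X'\subseteq X$ be a finite convex subcomplex. Choose an integer $M\geq1$ such that all weights of cuts at its cone vertices belong to $M^{-1}\Z$. Replace each of these cuts by consecutive copies of weight $1/M$, called \emph{unit cuts}. Consider a square of $X'$ with cone corners $c,c'$ and base corners $v,v'$. By \eqref{eq:length}, equally many unit cuts at $c$ and at $c'$ separate $v$ from $v'$. Join them in pairs by the order-preserving bijection. Doing so for every square gives a finite graph whose vertices are the unit cuts. Its components are the \emph{walls} of $X'$.

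Map each wall to $X'$ by sending a unit cut at $c$ to $c$, and an edge to the corresponding diagonal from $c$ to $c'$. Two edges at the same unit cut correspond to disjoint edges of the link. Their diagonals therefore meet at angle at least $\pi/4+\pi/2+\pi/4=\pi$. So reduced paths in a wall map to geodesics, and every wall is an embedded convex tree, possibly a point. In particular, a wall contains at most one unit cut at each cone vertex.

A wall defines an $\F$-valued $1$-cochain on $X'$. Its value on the edge from a cone vertex $c$ to a neighbor $v$ is $h(v)$ if the wall contains a unit cut $h$ at $c$, and is $0$ otherwise. By the definition of the pairings, this cochain sums to $0$ around every square. As $X'$ is simply connected, it is the coboundary of a function on the vertices. We say that the wall \emph{separates} two base vertices if this function takes different values at them. Equivalently, along any edge path $v_0,c^1,v_1,\ldots,c^l,v_l$ between them in $X'$, there is an odd number of indices $i$ for which the wall contains a unit cut at $c^i$ separating $v_{i-1}$ from $v_i$.

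For base vertices $x,y\in X'$, let $d(x,y)$ be $1/M$ times the number of walls separating them. Multiplying $M$ by an integer replaces each wall by that many copies, so $d$ does not depend on $M$. If $X'\subseteq X''$, convexity shows that each wall of $X''$ meets $X'$ in a single wall of $X'$ or not at all. So $d$ does not depend on $X'$ either. Every finite set lies in a finite convex subcomplex. Hence $d$ is a $G$-invariant kernel on the base vertices of $X$. On each finite set it is a positive combination of cut pseudometrics, so it is of negative type. Define
\[
\psi(g)=d(\tilde o_0,g\tilde o_0)+\dist(\tilde o_0,g\tilde o_0).
\]

\emph{Step 3: a lower bound.}
Let $x\neq y$ be base vertices and take $X'=[x,y]$. The neighbors in $X'$ of a cone vertex $c\in X'$ are either \emph{backward}, that is closer to $x$, or \emph{forward}, that is closer to $y$. Suppose that $c$ lies in block $j$ and has only one backward neighbor $v$. We claim that
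\begin{equation}\label{eq:lower}
d(x,y)\geq\tau_j/2.
\end{equation}

Regard the neighbors of $c$ as elements of $V_k$. There is either one forward neighbor $v_1$, or there are two, $v_1$ and $v_2$, which are adjacent in $\Theta_k$. In the coordinates coming from the vectors $e_\bullet,e'_\bullet$ in each copy of $B_j$, every element of $V_k$ has even weight. In the second case $v_1+v_2$ has weight $2$ and $v+v_1\notin\{0,v_1+v_2\}$, so $v+v_1$ has a nonzero coordinate outside the support of $v_1+v_2$. In both cases, then, a cut of weight $\tau_j/2$ separates $v$ from $v_1$ and does not separate the forward neighbors from each other.

Consider the wall through one of its unit cuts, and a shortest edge path from $x$ to $y$ through $v,c,v_1$. Suppose that the wall contains another cone vertex $c'$ of this path. By convexity, the geodesic from $c$ to $c'$ starts along the diagonal of a square whose base corners are separated by the cut. This square lies in $[c,c']$, so its base corners are both backward or both forward. That is impossible. Hence the wall separates $x$ from $y$. Distinct unit cuts at $c$ lie in distinct walls, so \eqref{eq:lower} follows.

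\emph{Step 4: properness and values.}
Let $g\neq e$, $x=\tilde o_0$ and $y=g\tilde o_0$. Choose a cone vertex of $[x,y]$ of maximal level $k$, say in block $j$. We may take $M=2\cdot3^j$, so $\psi(g)\in(2\cdot3^j)^{-1}\Z$.

If a cone vertex has two backward neighbors, move to the opposite corner of the square they span. This changes the level by one and decreases the distance to $x$ by two. Starting at level $k$, we eventually reach a cone vertex with one backward neighbor. Its level $k'$ satisfies $k-k'\leq\dist(x,y)$. If $k'$ lies in block $j$ or $j-1$, then \eqref{eq:lower} gives $\psi(g)\geq\tau_{j-1}/2$. Otherwise $\psi(g)\geq k-k'\geq k_j-k_{j-1}\geq\tau_{j-1}$. This proves \eqref{eq:values}.

Since $\tau_j\to\infty$, a bound on $\psi(g)$ bounds both $\dist(x,y)$ and the levels in $[x,y]$. Only finitely many edge paths from $x$ satisfy such bounds, and $G$ acts freely on base vertices. So $\psi$ is proper.
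\end{proof}

\begin{cor}\label{cor:positive}
The group $G$ of Proposition~\ref{prop:walls} has the Haagerup property. If $2<p<\infty$ and
\begin{equation}\label{eq:fast}
\sum_j3^j\tau_j^{-1/\sigma_p}<\infty,
\end{equation}
then $\Lambda_p(G)=1$.
\end{cor}

\begin{proof}
The sum of $s^{-1-1/\sigma_p}$ over the $j$th set in \eqref{eq:values} is $O(3^j\tau_{j-1}^{-1/\sigma_p})$. Apply Theorem~\ref{thm:blaschke}.
\end{proof}

\section{The $p$-AP and the $p$-operator ITAP for exact groups}

In this section we combine the preceding results, pass to finitely generated groups, and treat amalgamated free products.

\subsection{Prescribing the set of exponents}

\begin{prop}\label{prop:negative}
Let $(\tau_j)$ be a nondecreasing unbounded sequence of positive integers. Let $p_1,p_2,\ldots$ be exponents in $[2,\infty)$, each of which equals $2$ or satisfies \eqref{eq:slow}. Then there is an exact group $G$ as in Proposition~\ref{prop:walls} that fails the $p_i$-AP for every $i$.
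\end{prop}

\begin{proof}
Let $(q_{i,j})_j$ be the polynomials given by Proposition~\ref{prop:polynomials} for $p_i$. Choose $d_j\geq\max_{i\leq j}\deg q_{i,j}$. Choose $\varepsilon_j>0$ so that, for every $i\leq j$, the sum of the moduli of the coefficients of $q_{i,j}$ and $q_{i,j-1}$ is at most $2^{-j}/\varepsilon_j$, where $q_{i,0}=0$. Choose $N_j$ with $n_j^2/N_j\leq\varepsilon_j$. Apply Theorem~\ref{thm:realization} to the resulting cubical system, taking $k_{j+1}-k_j\geq\tau_j$.

Fix $i$. For $j\geq i$, write $q_{i,j}(x)=\sum_nc_{j,n}x^n$ and put $\omega_j=\sum_nc_{j,n}m_{(j,n)}$. These functions have disjoint supports, and $|\langle1,\omega_j\rangle-q_{i,j}(1)|\leq2^{-j}$. For $j>\max\{i,p_i\}$, Theorem~\ref{thm:realization}(ii) and Lemma~\ref{lem:cube} give
\[
\|\omega_j-\omega_{j-1}\|_{Q_{p_i}}\leq\|D_j(P_{N_j})\|_{p_i}+2^{1-j},
\]
where $D_j$ is the polynomial of Proposition~\ref{prop:polynomials}. The right side is summable, so Lemma~\ref{lem:criterion} applies.
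\end{proof}

The next lemma uses a classical embedding construction.

\begin{lem}\label{lem:fg} (cf.\ \cite{NN})
Let $G$ be a countable exact group with the Haagerup property. There is a two-generated exact group $\Gamma$ with the Haagerup property such that, for every $p\in(1,\infty)$,
\begin{enumerate}
\item[(i)] if $\Lambda_p(G)=1$, then $\Lambda_p(\Gamma)=1$;
\item[(ii)] if $\Gamma$ has the $p$-AP, then so does $G$.
\end{enumerate}
\end{lem}

\begin{proof}
List the elements of $G$ as $g_1,g_2,\ldots$. Define $f\in G^{\Z}$ by $f(2^i)=g_i$, with $f=e$ elsewhere. Let $\Gamma\leq G^{\Z}\rtimes\Z$ be generated by $f$ and the shift. The supports of two different translates of $f$ have at most one common point. Their commutator is therefore supported at one point, and every point and every value $[g_i,g_{i'}]$ occur. So $\Gamma$ contains the normal subgroup $N=\bigoplus_{\Z}[G,G]$, and $\Gamma/N$ is metabelian. Hence $\Gamma$ is exact and has the Haagerup property. If $\Gamma$ has the $p$-AP, then so does $[G,G]$, and so does its extension $G$ by an abelian group.

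Suppose that $\Lambda_p(G)=1$. Restricting multipliers to $[G,G]$, multiplying them over finitely many coordinates and extending by zero shows that $\Lambda_p(N)=1$. Let $u$ be finitely supported on $N$, and extend it by zero to $\Gamma$. Let $F\subseteq\Gamma$ be a nonempty finite set that injects into $\Gamma/N$, and put
\[
u_F(g)=\frac1{|F|}\sum_{a,b\in F}u(a^{-1}gb).
\]
A factorization \eqref{eq:factor} of $u$ on $N$ gives one on $\Gamma$, with the same bounds, in which vectors from different cosets of $N$ have disjoint supports. The vectors $|F|^{-1/p'}\sum_{a\in F}\eta_{xa}$ and $|F|^{-1/p}\sum_{b\in F}\xi_{yb}$ then show that $\|u_F\|_{M_p}\leq\|u\|_{M_p}$. As $u\to1$ pointwise on $N$, $u_F(g)$ tends to $|\bar g\bar F\cap\bar F|/|\bar F|$, where bars denote images in $\Gamma/N$. Taking F{\o}lner sets for $\bar F$ proves (i).
\end{proof}

\begin{thm}\label{thm:main}
Let $I\subseteq[2,\infty)$ be empty or of the form $(r,\infty)$ or $[r,\infty)$, where $2\leq r<\infty$. There is a two-generated exact group $\Gamma$ with the Haagerup property such that the following are equivalent for every $p\in(1,\infty)$:
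\begin{enumerate}
\item[(i)] $\max\{p,p'\}\in I$.
\item[(ii)] $\Lambda_p(\Gamma)=1$.
\item[(iii)] $\Gamma$ is $p$-weakly amenable.
\item[(iv)] $\Gamma$ has the $p$-AP.
\end{enumerate}
Thus these sets $I$ are exactly the sets $I(\Gamma)$ of discrete groups.
\end{thm}

\begin{proof}
The implications (ii)$\Rightarrow$(iii)$\Rightarrow$(iv) always hold, and by duality we may assume $p\geq2$. If $I=[2,\infty)$, take $\Gamma=\Z$. Otherwise, by Lemma~\ref{lem:fg}, it suffices to find a countable exact group $G$ with the Haagerup property that has $\Lambda_p(G)=1$ for $p\in I$ and fails the $p$-AP for $p\notin I$.

We apply Proposition~\ref{prop:negative} with the following choices. Recall that $\sigma_p$ is strictly decreasing in $p$.

If $I=\emptyset$, take $\tau_j=j$ and $p_i=i+2$.

If $I=(2,\infty)$, take $\tau_j=3^{j^2}$ and $p_i=2$. Then \eqref{eq:fast} holds for all $p>2$.

If $I=(r,\infty)$ with $r>2$, take
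\[
\tau_j=\max_{1\leq l\leq j}\big\lceil3^{\sigma_rl}\,l^{-3-3\sigma_r}\big\rceil,\qquad p_i=r.
\]
Then \eqref{eq:slow} holds at $r$. For $p>r$, the terms of \eqref{eq:fast} decay exponentially.

If $I=[r,\infty)$ with $r>2$, take $\tau_j=\lceil(j^23^j)^{\sigma_r}\rceil$, and let $p_i\in(2,r)$ increase to $r$. Then \eqref{eq:slow} holds at every $p_i$, and \eqref{eq:fast} holds for all $p\geq r$.

In each case, Corollary~\ref{cor:positive} gives the Haagerup property and $\Lambda_p(G)=1$ for $p\in I$. Every $p\in[2,\infty)\setminus I$ is at most some $p_i$. Since $G$ fails the $p_i$-AP, it fails the $p$-AP by \cite[Proposition~6.3]{ALR}. The same proposition shows that no other sets $I(\Gamma)$ occur.
\end{proof}

\begin{cor}\label{cor:roe}
Let $I$ and $\Gamma$ be as in Theorem~\ref{thm:main}, and let $1<p<\infty$. Each of the following holds if and only if $\max\{p,p'\}\in I$.
\begin{enumerate}
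\item[(i)] $F^p_\lambda(\Gamma)$ has the $p$-OAP.
\item[(ii)] $B^p_u(|\Gamma|)^\Gamma$ has the $p$-OAP.
\item[(iii)] $\Gamma$ has the $p$-operator ITAP, that is, $B^p_u(|\Gamma|,S)^\Gamma=F^p_\lambda(\Gamma)\otimes S$ for all closed subspaces $S\subseteq K(\ell^p)$.
\item[(iv)] $(B^p_u(|\Gamma|)\otimes S)^\Gamma=B^p_u(|\Gamma|)^\Gamma\otimes S$ for all such $S$.
\end{enumerate}
\end{cor}

\begin{proof}
Condition (i) is equivalent to the $p$-AP by \cite[Theorem~5.5]{ALR}. Since $\Gamma$ is exact, so are the others, by \cite[Theorem~6.10]{Chung}.
\end{proof}

\begin{cor}\label{cor:haagerup}
There is a two-generated exact group with the Haagerup property that does not have the Haagerup--Kraus approximation property. It can be chosen to fail the $p$-AP for every $p\in(1,\infty)$, or to have the $p$-AP for every $p\neq2$.
\end{cor}

\begin{proof}
Take $I=\emptyset$ or $I=(2,\infty)$.
\end{proof}

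\begin{rem}
When $\max\{p,p'\}\notin I$, Corollary~\ref{cor:roe} shows that the fixed-point identity in (iii) fails for some coefficient space $S$. Our arguments do not decide whether it fails for $S=\mathbb C$.
\end{rem}

\subsection{Amalgamated free products}

\begin{thm}\label{thm:amalgam}
There is an amalgamated free product of two countable free groups that fails the $p$-AP for every $p\in(1,\infty)$.
\end{thm}

\begin{proof}
Consider the system with $B_j=\F$, one type $t_j$ for each $j$, and $\mu^\pm_{t_j}=\delta_1$. Apply Theorem~\ref{thm:realization} with $\varepsilon_j=2^{-j}$. Then $\|m_{t_j}-m_{t_{j-1}}\|_{Q_p}\leq2^{1-j}$ for $2\leq p\leq j$.

The map $X\to Y$ lifts to the universal cover $\widetilde Y$, and the lift is equivariant for a homomorphism $G\to\pi_1(Y)$. Since $\widetilde Y$ is CAT(0), the elements $g_w$ have distinct images. Pushing forward along a homomorphism does not increase $Q_p$-norms. By Lemma~\ref{lem:criterion} and duality, $\pi_1(Y)$ fails the $p$-AP for every $p$.

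Use the even and odd edges from the proof of Lemma~\ref{lem:exact}. The even edges of $Y$ form two connected graphs $Y_0\ni o_0$ and $Y_1\ni o_1$, and every odd edge joins $Y_0$ to $Y_1$. Let $Z$ be the union of the hyperplanes dual to the odd edges. Then $Y$ is the double mapping cylinder of two maps of graphs $Z\to Y_0$ and $Z\to Y_1$. These maps are immersions, because the links of $Y$ have no multiple edges.

Add edges to $Z$ to obtain a connected graph $Z'$. For each added edge, attach a new edge to each $Y_i$ as its image. This gives immersions $Z'\to Y_i'$ of countable connected graphs, which are injective on fundamental groups. Their double mapping cylinder $Y'$ has fundamental group
\[
\pi_1(Y_0')*_{\pi_1(Z')}\pi_1(Y_1').
\]
Each new square has a free side, so $Y'$ collapses onto the union of $Y$ with some edges. Thus $\pi_1(Y)$ is a free factor of $\pi_1(Y')$. Since the $p$-AP passes to subgroups, $\pi_1(Y')$ fails it for every $p$.
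\end{proof}

\begin{thebibliography}{99}

\bibitem{ALR} G.~An, J.-J.~Lee and Z.-J.~Ruan, On $p$-approximation properties for $p$-operator spaces, \emph{J. Funct. Anal.} 259 (2010), 933--974.

\bibitem{AIM} Y.~Arano, Y.~Isono and A.~Marrakchi, Ergodic theory of affine isometric actions on Hilbert spaces, \emph{Geom. Funct. Anal.} 31 (2021), 1013--1094.

\bibitem{AGS} G.~Arzhantseva, E.~Guentner and J.~\v{S}pakula, Coarse non-amenability and coarse embeddings, \emph{Geom. Funct. Anal.} 22 (2012), 22--36.

\bibitem{BH} M.~R.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{BO} N.~P.~Brown and N.~Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Amer. Math. Soc., 2008.

\bibitem{dCH} J.~de Canni\`ere and U.~Haagerup, Multipliers of the Fourier algebras of some simple Lie groups and their discrete subgroups, \emph{Amer. J. Math.} 107 (1985), 455--500.

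\bibitem{Chepoi} V.~Chepoi, Graphs of some CAT(0) complexes, \emph{Adv. in Appl. Math.} 24 (2000), 125--179.

\bibitem{CCJJV} P.-A.~Cherix, M.~Cowling, P.~Jolissaint, P.~Julg and A.~Valette, \emph{Groups with the Haagerup property}, Birkh\"auser, 2001.

\bibitem{Chung} Y.~C.~Chung, On some $p$-approximation properties of discrete groups and $\ell^p$ uniform Roe algebras, arXiv:2606.27230, 2026.

\bibitem{Daws} M.~Daws, $p$-operator spaces and Fig\`a-Talamanca--Herz algebras, \emph{J. Operator Theory} 63 (2010), 47--83.

\bibitem{Enflo} P.~Enflo, A counterexample to the approximation problem in Banach spaces, \emph{Acta Math.} 130 (1973), 309--317.

\bibitem{GH} E.~Guentner and N.~Higson, Weak amenability of CAT(0)-cubical groups, \emph{Geom. Dedicata} 148 (2010), 137--156.

\bibitem{HK} U.~Haagerup and J.~Kraus, Approximation properties for group $C^*$-algebras and group von Neumann algebras, \emph{Trans. Amer. Math. Soc.} 344 (1994), 667--699.

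\bibitem{HdL} U.~Haagerup and T.~de Laat, Simple Lie groups without the approximation property, \emph{Duke Math. J.} 162 (2013), 925--964.

\bibitem{LdlS} V.~Lafforgue and M.~de la Salle, Noncommutative $L^p$-spaces without the completely bounded approximation property, \emph{Duke Math. J.} 160 (2011), 71--116.

\bibitem{LP} V.~A.~Liskevich and M.~A.~Perelmuter, Analyticity of submarkovian semigroups, \emph{Proc. Amer. Math. Soc.} 123 (1995), 1097--1104.

\bibitem{NN} B.~H.~Neumann and H.~Neumann, Embedding theorems for groups, \emph{J. London Math. Soc.} 34 (1959), 465--479.

\bibitem{Osajda} D.~Osajda, Small cancellation labellings of some infinite graphs and applications, \emph{Acta Math.} 225 (2020), 159--191.

\bibitem{Sz} A.~Szankowski, Subspaces without the approximation property, \emph{Israel J. Math.} 30 (1978), 123--129.

\bibitem{Tu} J.-L.~Tu, Remarks on Yu's ``property A'' for discrete metric spaces and groups, \emph{Bull. Soc. Math. France} 129 (2001), 115--139.

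\bibitem{Ver} I.~Vergara, The $p$-approximation property for simple Lie groups with finite center, \emph{J. Funct. Anal.} 273 (2017), 3463--3503.

\bibitem{Wise} D.~T.~Wise, Complete square complexes, \emph{Comment. Math. Helv.} 82 (2007), 683--724.

\end{thebibliography}
\end{document}
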